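\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mA}{\mathcal A}
\newcommand{\mE}{\mathcal E}
\newcommand{\mM}{\mathcal M}
\newcommand{\mS}{\mathcal S}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bH}{\mathbf H}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\gr}{\nabla}
\DeclareMathOperator{\dv}{div}

\title{Three-dimensional steady water waves of arbitrary momentum
under elastic membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We construct doubly periodic travelling waves on a three-dimensional,
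infinitely deep, irrotational ocean covered by a membrane whose bending
energy is the Willmore functional. There is a wave for every value of the
momentum, and the heights of these waves are unbounded. The membrane is
allowed to overhang and to touch itself, but not to cross itself. Away from
finitely many points it consists of $C^{1,\alpha}$ sheets, and it is smooth
wherever it does not touch itself. A periodic Li--Yau inequality excludes
contact in an explicit range. This yields smooth hexagonal waves of finite
amplitude, also for a sheet that resists only bending.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

We consider an ideal fluid of unit density and infinite depth, which moves
irrotationally under gravity beneath a thin, frictionless, massless elastic
membrane. We look for waves that travel at constant speed without change of
shape and are periodic in two horizontal directions. This is the basic model
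of short-crested waves under a floating ice sheet or a large flexible
platform.

\medskip

For two-dimensional flows there is a theory that does not assume small
amplitude. Toland \cite{T} and Baldi and Toland \cite{BT} obtained periodic
waves by maximizing a Lagrangian in conformal variables, under hypotheses that
make the membrane stiff enough to prevent self-intersection. Akers, Ambrose
and Sulon \cite{AAS} proved a global bifurcation theorem, and their
computations show that branches can end in self-intersecting waves.

The three-dimensional model, in which the bending energy is the Willmore
functional, is due to Plotnikov and Toland \cite{PT1}. In \cite{PT2} they
formulated its periodic travelling waves as critical points of a Lagrangian,
with a stretching energy defined through a reference configuration, and
sketched an existence proof. Doubly periodic hydroelastic waves of small
amplitude were constructed by Ahmad, Groves and Nilsson \cite{AGN}. For doubly
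periodic waves without bending we refer to \cite{CN,IP} at small amplitude,
and to the global bifurcation theory of Hilder, To and Wahl\'en \cite{HTW}.

\medskip

Here we give an existence and regularity theory in three dimensions with no
restriction on the momentum, on the periods or on the size of the elastic
constants. Three difficulties have to be met. Conformal mappings of the fluid
domain are no longer available. The bending energy is invariant under
dilations, so that it does not control the slope of the surface, even when it
is small. Finally, nothing prevents a wave of large momentum from touching
itself. We therefore make self-contact part of the problem, and prove that it
is the only obstruction to a classical solution. To our knowledge, waves of
arbitrary momentum have not been obtained before for this model.

\medskip

The remainder of the Introduction contains the equations, the hypotheses, the
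main theorem and two families of examples.

\subsection{The physical problem}\label{physical}

Gravity $g>0$ acts in the negative $z$-direction and the wave travels in the
$x$-direction. Given wavenumbers $k,l>0$, let
\[
\Lambda=\{(\pi i/k,\pi j/l): i,j\in\Z,\ i+j\text{ even}\},\qquad
\T=\R^2/\Lambda,\qquad M=\T\times\R .
\]
Thus $\Lambda$ is the period lattice of $\cos kx\cos ly$, and
$|\T|=2\pi^2/(kl)$. We denote by $2\rho$ the length of a shortest nonzero
vector in $\Lambda$. \emph{Symmetric} means invariant under the group $G$ of
order four generated by $x\mapsto-x$ and $y\mapsto-y$.

A \emph{classical wave} with speed $c$ consists of a smooth embedded torus
$\Sigma\subset M$ which separates the two ends of $M$, the region $\Om$ below
it, and a function $\Phi=x+\phi$, with $\phi$ bounded and periodic, such that
\begin{subequations}\label{classical}
\begin{align}
\Delta\Phi&=0&&\text{in }\Om,\\
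\partial_n\Phi&=0&&\text{on }\Sigma,\\
\gr\phi&\to0&&\text{as }z\to-\infty,\\
\tfrac12c^2(1-|\gr\Phi|^2)-gz&=P&&\text{on }\Sigma.\label{dynamic}
\end{align}
\end{subequations}
Here $n$ is the unit normal pointing out of the fluid, and
\begin{equation}\label{pressure}
P=-2D\big(\Delta_\Sigma H+2H(H^2-K)\big)+2TH
\end{equation}
is the pressure needed to deform the membrane. In this formula
$H=\frac12\dv_\Sigma n$ and $K$ are the mean and Gauss curvatures, $D$ is the
flexural rigidity and $T$ is the tension. The velocity of the fluid in the rest
frame is $-c\gr\phi$, and the \emph{momentum} of one period is
$\mu=-c\int_\Om\phi_x$. The \emph{height} of the wave is
$h=\max_\Sigma z-\min_\Sigma z$.

\medskip

To allow for contact we count the surface with multiplicity. A \emph{box} is
a small circular cylinder
\[
Q=\{(\xi,t):\xi\in U_{2s},\ |t|<b\},\qquad U_r=\{\xi\in\R^2:|\xi|<r\},
\]
in orthonormal coordinates with an arbitrary origin and axis. A measure is
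\emph{stacked} in $Q$ if its restriction to $Q$ is the sum of the area
measures of the graphs of finitely many functions
\[
-b<u_1\le u_2\le\dots\le u_N<b,\qquad
u_i\in C^1(\overline U_{2s})\cap W^{2,2}(U_{2s}).
\]
These graphs are its \emph{sheets}. With $u_0=-b$ and $u_{N+1}=b$, the
possibly empty sets $\{u_i<t<u_{i+1}\}$ are its \emph{layers}. Where two sheets
coincide, so do their tangent planes and, almost everywhere, their
vector-valued second fundamental forms $\II$. We write $\bH$ for the trace of
$\II$, so that $|\bH|=2|H|$.

A \emph{configuration} is a pair $(\s,\Om)$ with the following properties.
\begin{itemize}
\item[($i$)] $\s$ is a measure with compact support $\Sigma\subset M$, and
$\s(B_r)\le Cr^2$ for all balls $B_r$.
\item[($ii$)] Each point of $\Sigma$, outside a finite \emph{exceptional set}
$Z$, lies in a box in which $\s$ is stacked, and $\II\in L^2(\s)$.
\item[($iii$)] The fluid domain $\Om$ is a union of components of
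$M\setminus\Sigma$ which includes the lower end and not the upper end. The
other components contain air. In each box the layers, empty ones included,
are alternately fluid and air.
\end{itemize}
The \emph{multiplicity} at $q$ is
$\theta(q)=\lim_{r\to0}\s(B_r(q))/(\pi r^2)$; the limit exists by Lemma
\ref{monotonicity} below. Outside $Z$ it is the number of sheets through $q$.
A \emph{contact point} is a point at which $\theta\ge2$.

A \emph{weak wave} is a configuration, together with $c$ and $\Phi=x+\phi$,
where $\phi$ is bounded and $\gr\phi\in L^2(\Om)$, such that
\begin{equation}\label{kinematic}
\int_\Om\gr\Phi\cdot\gr\psi=0
\end{equation}
for all bounded $\psi\in H^1(\Om)$ that vanish at great depth, and
\begin{multline}\label{weak}
\int\Big\{D\,\bH\cdot\Big(\sum_a\gr^2X(e_a,e_a)+\gr_{\bH}X
-2\sum_{a,b}(e_a\cdot\gr_{e_b}X)\,\II(e_a,e_b)\Big)
+(2DH^2+T)\dv_\Sigma X\Big\}\,d\s\\
+\int_\Om\Big\{g\dv(zX)+\frac{c^2}2(|\gr\Phi|^2-1)\dv X
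-c^2\,\gr\Phi\cdot\gr_{\gr\Phi}X\Big\}=0
\end{multline}
for all vector fields $X\in C_c^\infty(M;\R^3)$. Here $e_1,e_2$ is an
orthonormal basis of the tangent plane. Condition \eqref{kinematic} says that
no fluid crosses any sheet. Condition \eqref{weak} is the balance of forces.
It is required across the contact set and at the exceptional points, and for a
smooth embedded surface it is equivalent to \eqref{dynamic}.

\subsection{Hypotheses}

We write
\[
A=\s(M),\qquad \nu=A/|\T|,\qquad W=\int H^2\,d\s
\]
for the area, the stretch and the Willmore energy of one period.

\medskip
\noindent\textbf{Hypothesis (H1).} (\emph{Elastic energy}) The elastic energy
of one period is
\[
\mE=2DW+|\T|\,S(\nu),
\]
where $D>0$, $S\in C^1[1,\infty)$ and $S\ge0=S(1)$. The tension in
\eqref{pressure} is $T=S'(\nu)$.

\medskip

This is the energy of a membrane that resists bending and change of area, and
stores the energy $S(\nu)+2D\nu H^2$ per unit reference area when its local
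stretch is $\nu$. If $S$ is convex, Jensen's inequality shows that, for a given
shape, a uniform stretch has the least energy.

\medskip
\noindent\textbf{Hypothesis (H2).} (\emph{Growth}) $S(\nu)\to\infty$ as
$\nu\to\infty$.

\medskip

No rate of growth is required, and $S$ may vanish on an arbitrarily long
interval. A constant tension $T>0$ corresponds to $S(\nu)=T(\nu-1)$. The pure
bending model $S=0$ does not satisfy (H2), but it is covered by Theorem
\ref{thm:hex}.

\subsection{Main result and methods}

\begin{theorem}\label{thm:physical}
Suppose that \emph{(H1,2)} hold, and let $k,l>0$.

\emph{(Existence).} For every $\mu>0$ there is a symmetric weak wave with
momentum $\mu$, speed $c>0$ and connected surface $\Sigma$. Its height tends
to infinity as $\mu\to\infty$.

\emph{(Regularity).} Its sheets are locally of class $C^{1,\alpha}$ for some
$\alpha>0$, and its exceptional points are contact points. There is a dense,
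relatively open subset of $\Sigma$, containing every point that is not a
contact point, on which $\Sigma$ is $C^\infty$ and $\Phi$ is $C^\infty$ up to
the boundary.

\emph{(Contact).} Either the wave is a classical solution of
\eqref{classical}, or it has a contact point and
\begin{equation}\label{LiYau}
\frac{W}{4\pi}+\frac{A-|\T|}{\pi\rho^2}\ \ge\ 1 .
\end{equation}
\end{theorem}

The wave is obtained by minimizing the total energy at fixed momentum, as was
done for small solitary waves in \cite{Bu,GHW}. Its energy does not exceed that
of any smooth admissible surface (Section \ref{sec:energy}), so \eqref{LiYau}
can be ruled out by exhibiting one trial surface. For instance, when the tension
is a constant $T>0$, the wave is classical if some trial surface has energy less
than $\min\{8\pi D,\pi\rho^2T\}$.

We first add a small multiple of $\int|\II|^4$ to the energy, in the manner of
\cite{SU,KLL}, and minimize over tori that may touch themselves. The main work
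is to obtain estimates that survive the removal of this term (Section
\ref{sec:existence}). The plan of comparing the surface with a flattened copy
of itself, and of isolating finitely many points at which curvature
concentrates, is that of Simon \cite{S} for embedded Willmore minimizers. Two
observations allow us to use it here. First, a stack of touching sheets can be
flattened without disturbing their order, because $W^{2,2}$ embeds in $L^\infty$
in two dimensions. Second, any change of the fluid domain within a ball of
radius $r$ changes the kinetic energy by $O(\sqrt r)$, because the ball has
capacity $O(r)$. This needs no regularity of the domain, which may have slits
and cusps. The equations and the smoothness of the wave are derived in Section
\ref{sec:Euler}. Inequality \eqref{LiYau}, a periodic form of the inequality
of Li and Yau \cite{LY}, is proved and applied in Section \ref{sec:contact}.

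\subsection{Illustrative examples}

A wave is \emph{three-dimensional} if $\Sigma$ is not invariant under any
one-parameter group of horizontal translations. In both examples
$S(\nu)=T(\nu-1)$, and $I=\mu/|\T|$ is the momentum per unit area. The linear
wave $\cos kx\cos ly$ has speed $c_0$, where
\[
c_0^2=\frac{\kappa}{k^2}\,(g+T\kappa^2+D\kappa^4),\qquad
\kappa=\sqrt{k^2+l^2}.
\]

\begin{theorem}[Smooth hexagonal waves]\label{thm:hex}
Let $l=k/\sqrt3$, $T\ge0$ and $g+\frac43Tk^2\le\frac72Dk^4$. Whenever
\[
0<c_0I\le Dk^2/8,
\]
there is a symmetric, three-dimensional, classical wave with momentum $I$ per
unit area.
\end{theorem}

For pure bending, this covers all wavelengths $2\pi/k$ up to that of the
slowest linear plane wave, for which $g=3Dk^4$. To indicate the size of the
range, we note that when bending dominates, a linear wave with the largest
permitted momentum would have maximum slope about $0.53$.

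\begin{theorem}[Arbitrarily high three-dimensional waves]\label{thm:tall}
Let $g,D,T,k>0$. For every sufficiently large $I$ there is $l_0>0$ such that,
for $0<l<l_0$, the wave in Theorem \ref{thm:physical} is three-dimensional and
has height $h\ge\frac14I\sqrt{\pi/(kT)}$.
\end{theorem}

\begin{remark}
For large momentum we do not exclude contact or exceptional points, and we do
not estimate the size of the contact set. Nor do we claim that, on a fixed
lattice, the waves remain three-dimensional for all $\mu$.
\end{remark}

\section{The energy}\label{sec:energy}

\subsection{The mathematical formulation}

Let $\mS$ be the set of smooth embeddings of a torus in $M$ that induce an
isomorphism of fundamental groups and have symmetric image. The
\emph{admissible set} $\mA$ consists of the $W^{2,4}$ immersions that are
$C^1$-limits of elements of $\mS$. We do not distinguish between an immersion
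and its reparametrizations.

To $f\in\mA$ we associate its image $\Sigma$, its area measure $\s$, counted
with multiplicity, and the set $\Om$ of points of $M\setminus\Sigma$ from
which a path to the upper end has odd intersection number with $f$. Lemma
\ref{box} below shows that $(\s,\Om)$ is a configuration with $Z=\emptyset$.
Every vertical line meets $\Sigma$, so $\nu\ge1$. By the Gauss--Bonnet theorem
and approximation,
\begin{equation}\label{GB}
\int|\II|^2\,d\s=4W\qquad\forall f\in\mA .
\end{equation}

To express the kinetic energy, let $\Om$ be a symmetric open set with
$\{z<z_0\}\subset\Om\subset\{z<z_0+h\}$. For bounded
$\phi\in H^1_{\rm loc}(\Om)$ with $\gr\phi\in L^2(\Om)$, put
\begin{align*}
\mM_\Om(\phi)&=\lim_{d\to\infty}\int_{\Om\cap\{z>-d\}}
\big(1-|\gr(x+\phi)|^2\big)\\
&=-2\int_{\Om\cap\{z>z_0\}}\phi_x-\int_\Om|\gr\phi|^2 .
\end{align*}
The second equality holds because $\phi_x$ has zero mean on each level below
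$z_0$; the integral $\int_\Om\phi_x$ is always understood in this sense. The
\emph{added mass} is $m(\Om)=\sup\mM_\Om$. Since
$-2\phi_x-|\gr\phi|^2\le1$,
\begin{equation}\label{mh}
0\le m(\Om)\le|\T|\,h .
\end{equation}

\begin{lemma}\label{potential}
The supremum is attained by a function with $|\phi|\le\pi/k$, whose gradient is
unique. It satisfies \eqref{kinematic}, and
$m(\Om)=\int_\Om|\gr\phi|^2=-\int_\Om\phi_x$.
\end{lemma}

\begin{proof}
By concavity and symmetry we may restrict attention to functions $\phi$ that
are odd in $x$. These vanish on the planes $x\in(\pi/k)\Z$. In each slab
$i\pi/k<x<(i+1)\pi/k$, truncate $x+\phi$ to the interval
$[i\pi/k,(i+1)\pi/k]$. This preserves the traces on the planes and the
periodicity of $\phi$, and does not decrease $\mM_\Om$. Hence there is a
maximizing sequence with $|\phi|\le\pi/k$ and with gradients bounded in $L^2$,
and a weak limit is a maximizer. The other assertions follow from strict
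concavity in $\gr\phi$ and from the first variation.
\end{proof}

Thus the flow $-c\gr\phi$ has momentum $\mu=cm$ and kinetic energy
$\mu^2/(2m)$. The total energy at momentum $\mu$ is
\[
J=\mE+V_g+\frac{\mu^2}{2m(\Om)},\qquad
V_g=g\int_{\Om\triangle\{z<0\}}|z|,
\]
and we put $J_*=\inf_\mA J$. It is finite, by \eqref{trial m} below.

\subsection{The theorem in the variational setting}

We say that $f_j\in\mA$ \emph{converges off $Z$} to a configuration $(\s,\Om)$
with exceptional set $Z$ when the following three conditions hold.
\begin{itemize}
\item[($i$)] $\Sigma_j\to\Sigma$ in the Hausdorff distance, and $\s_j\to\s$
weakly as measures.
\item[($ii$)] Every compact subset of the fluid, or of the air, is contained in
the fluid, or the air, of $f_j$ for large $j$.
\item[($iii$)] Every point of $\Sigma\setminus Z$ lies in a box in which $\s_j$
is stacked for large $j$, with sheets that converge in $C^1$ to those of $\s$.
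\end{itemize}
Clearly $A$ and $V_g$ are continuous under such convergence.

\begin{theorem}\label{thm:all}
Suppose that \emph{(H1,2)} hold and $\mu>0$.

(a) \emph{(Existence of a limit).} There is a sequence $f_j\in\mA$ with
$J(f_j)\to J_*$ which converges, off a finite set $Z$, to a symmetric
configuration with connected surface, locally $C^{1,\alpha}$ sheets and
$J\le J_*$.

(b) \emph{(Euler equation).} With $\phi$ as in Lemma \ref{potential} and
$c=\mu/m(\Om)$, the limit is a weak wave.

(c) \emph{(Exceptional points).} $\theta\ge2$ on $Z$.

(d) \emph{(Regularity).} Near each point of $\Sigma\setminus Z$ at which
$\theta|_\Sigma$ is locally constant, $\Sigma$ and $\Phi$ are smooth and satisfy
the dynamic boundary condition \eqref{jump}. These points are dense in $\Sigma$
and include all points at which $\theta=1$.

(e) \emph{(Contact).} If there is a contact point, then \eqref{LiYau} holds.
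Otherwise the limit belongs to $\mS$, minimizes $J$ on $\mA$ and is a classical
wave.
\end{theorem}

Theorem \ref{thm:physical} follows, apart from the statement about the height.
For that, note that the dilation $z\mapsto\lambda z$, $\lambda\ge1$, applied to
$\Om$ and $\phi$, multiplies $m$ by at least $\lambda$. So $m$ is unbounded on
$\mS$, and therefore $J_*=o(\mu^2)$ as $\mu\to\infty$. By \eqref{mh},
\begin{equation}\label{height}
|\T|\,h\ge m(\Om)\ge\frac{\mu^2}{2J_*}\to\infty .
\end{equation}

\section{Existence theory}\label{sec:existence}

Here we prove part ($a$) of Theorem \ref{thm:all}. In this section and the
next, constants may depend on $g,D,S,k,l$ and $\mu$.

\subsection{Three technical observations}

The first observation is a form of Simon's monotonicity formula \cite{S}.

\begin{lemma}\label{monotonicity}
For any configuration or any $f\in\mA$, the multiplicity exists at every point
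$q$, and
\begin{equation}\label{mono}
\pi\theta(q)\le\frac{\s(B_R(q))}{R^2}+\frac14\int_{B_R(q)}H^2\,d\s,
\qquad 0<R\le\rho .
\end{equation}
There is a constant $C$ such that every $f\in\mA$ with $J(f)\le J_*+1$ satisfies
\begin{equation}\label{bounds}
A+W+\max_\Sigma|z|\le C,\qquad C^{-1}\le m\le C,\qquad\s(B_r)\le Cr^2 .
\end{equation}
\end{lemma}

\begin{proof}
The identity $\int\dv_\Sigma X\,d\s=-\int\bH\cdot X\,d\s$ holds for Lipschitz
fields that vanish near $Z$. Since $\s(B_r)\le Cr^2$ for a configuration, a
cut-off extends it to all Lipschitz fields. Let $w$ be the position vector
relative to $q$, and take $X=(\max\{|w|,r\}^{-2}-R^{-2})_+\,w$ with $r<R$. For
almost all $r$ and $R$ we obtain
\[
\frac{\s(B_r)}{r^2}+\int_{B_R\setminus B_r}\frac{(w\cdot n)^2}{|w|^4}\,d\s
\le\frac{\s(B_R)}{R^2}+\int_{B_R\setminus B_r}|H|\frac{|w\cdot n|}{|w|^2}\,d\s
+\frac1r\int_{B_r}|H|\,d\s .
\]
Hence, for all $r<R\le\rho$,
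\[
\frac{\s(B_r)}{r^2}\le\frac{\s(B_R)}{R^2}+\frac14\int_{B_R}H^2\,d\s
+\Big(\frac{\s(B_r)}{r^2}\int_{B_r}H^2\,d\s\Big)^{1/2}.
\]
This bounds $r^{-2}\s(B_r)$ in terms of $A$ and $W$. Letting $r\to0$, and then
$R\to0$, we obtain \eqref{mono} and the existence of $\theta$.

If $J\le J_*+1$, then $A$, $W$ and $1/m$ are bounded, by (H1,2). By
\eqref{mono}, the number of disjoint balls of radius $\rho$ with centres on
$\Sigma$ is bounded. Since $\Sigma$ is connected, its height is bounded, and so
is $m$ by \eqref{mh}. The bound on $V_g$ now bounds $|z|$ on $\Sigma$.
\end{proof}

The second observation describes admissible surfaces locally. A transversal
self-intersection persists under $C^1$-small perturbations, so $f\in\mA$ has
none. Its tangent plane is therefore a continuous function on $\Sigma$.

We fix small numbers $\delta,r_1>0$, to be chosen in Lemma \ref{decay}. A ball
$B_r(q)$ is \emph{flat} for $f$ if $r\le r_1$ and any two tangent planes at
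points of $\Sigma\cap B_r(q)$ make an angle of at most $\delta$. The largest
such radius, $r_f(q)$, is a positive Lipschitz function of $q$. A box $Q$ is
\emph{adapted} if each $\gamma\in G$ either maps $Q$ onto itself or maps
$\overline Q$ to a disjoint set.

\begin{lemma}\label{box}
There are constants $L$ and $N_0$, independent of $\delta$ and $r_1$ when these
are small, with the following property. Let $f\in\mA$ satisfy \eqref{bounds},
let $B_{Lr}(q)$ be flat, and let $\Sigma$ meet $B_r(q)$. Then there is an
adapted box $Q\subset B_{Lr}(q)$, with $B_r(q)\subset Q\cap\{|\xi|<s\}$, in which
$\s$ is stacked with at most $N_0$ sheets, and
\[
u_i\in W^{2,4},\qquad|\gr u_i|\le3\delta,\qquad|u_i|\le b-s .
\]
\end{lemma}

\begin{proof}
Let $\lambda$ be a large constant, and start with $(q',s)=(q,r)$. If
$0<|\gamma q'-q'|\le2\lambda s$ for some $\gamma\in G$, replace $q'$ by the
midpoint of $q'$ and $\gamma q'$, and $s$ by $(\lambda+1)s$. Since $G$ consists
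of commuting involutions, this enlarges the stabilizer $G'$ of $q'$, so the
process stops after at most two steps. With $L=(\lambda+1)^3$ we then have
$B_r(q)\subset B_s(q')$ and $B_{\lambda s}(q')\subset B_{Lr}(q)$. Moreover, every
$\gamma\notin G'$ moves $B_{\lambda s}(q')$ off itself.

Let $n_0$ be a unit normal at a point of $\Sigma\cap B_r(q)$. For $\gamma\in G'$,
choose the sign for which $\pm\gamma n_0$ is within an angle $\delta$ of $n_0$.
The sum of these vectors spans a $G'$-invariant line, which we take as the
$t$-axis, with origin $q'$. In $B_{\lambda s}(q')$ the tangent planes have slope
at most $3\delta$ over the $\xi$-plane. By lifting straight segments, we see
that each point of the torus that is mapped into $B_{\lambda s/4}(q')$ lies on a
graph over $U_{\lambda s/4}$ contained in $B_{\lambda s}(q')$. By \eqref{bounds}
there are at most $N_0$ such graphs, where $N_0$ does not depend on $\lambda$.

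Take $\lambda=40(N_0+1)$. Each graph oscillates by at most $s$ over
$\overline U_{2s}$. Hence, for one of the values $b=4s,8s,\dots,4(N_0+1)s$, none
of them meets $\{|\xi|\le2s,\ b-s\le|t|\le b+s\}$. This defines $Q$. The
corresponding graphs of the embeddings that approximate $f$ are disjoint, and so
are ordered. Along a subsequence their order is fixed, and it passes to the
limit.
\end{proof}

Since the constants in \eqref{bounds} may be enlarged, the lemma applies to any
given $f\in\mA$. In an adapted box, an element of $G$ that preserves the box
maps the $i$th sheet to itself or to the $(N+1-i)$th sheet, according to whether
it preserves or reverses the axis.

We shall use the following \emph{replacement}. Let $\chi$ be a smooth radial
function with $0\le\chi\le1$, equal to $1$ on $U_s$ and supported in
$U_{3s/2}$, with $s|\gr\chi|+s^2|\gr^2\chi|\le C$. Let
$-b<v_1\le\dots\le v_N<b$ be smooth functions on $\overline U_{3s/2}$ with the
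symmetry just described. Replace $u_i$ by
\begin{equation}\label{replace}
\tilde u_i=\chi v_i+(1-\chi)u_i ,
\end{equation}
and make the corresponding change in each image of $Q$ under $G$. The result
belongs to $\mA$. Indeed, apply \eqref{replace} to the $j$th approximating
embedding, with $v_i+(2i-N-1)/j$ in place of $v_i$. For large $j$ this gives
strictly ordered sheets inside $Q$, and hence an element of $\mS$. The fluid
domain is unchanged outside the boxes.

\medskip

The third observation concerns the added mass.

\begin{lemma}\label{mass}
($i$) Let $\Om$ and $\Om'$ be symmetric fluid domains, with boundaries in a
fixed slab, which agree outside at most four balls of small radius $r$. Then
$|m(\Om)-m(\Om')|\le C\sqrt r$.

($ii$) If $f_j$ converges off $Z$ to $(\s,\Om)$, then $m(\Om_j)\to m(\Om)$, and
the maximizers satisfy $1_{\Om_j}\gr\phi_j\to1_\Om\gr\phi$ in $L^2(M)$.
\end{lemma}

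\begin{proof}
($i$) Let $\phi$ be the maximizer for $\Om$. Let $0\le\psi_r\le1$ vanish on
the balls and equal $1$ outside their doubles, with $|\gr\psi_r|\le C/r$. By
Lemma \ref{potential}, $\|\phi\gr\psi_r\|_{L^2}\le C\sqrt r$. Also
$\|\psi_r\gr\phi\|_{L^2}\le\|\gr\phi\|_{L^2}\le C$ and
$\|(1-\psi_r)\gr\phi\|_{L^1}\le Cr^{3/2}$. Hence
\[
m(\Om')\ge\mM_{\Om'}(\psi_r\phi)=\mM_\Om(\psi_r\phi)\ge m(\Om)-C\sqrt r .
\]
Now interchange $\Om$ and $\Om'$.

($ii$) Along a subsequence, $\phi_j$ converges weakly in $H^1_{\rm loc}(\Om)$ to
a bounded function $\bar\phi$. Since $\Sigma$ has zero volume,
$1_{\Om_j}\gr\phi_j\rightharpoonup1_\Om\gr\bar\phi$ in $L^2(M)$. Therefore
\begin{equation}\label{usc}
\limsup m(\Om_j)\le\mM_\Om(\bar\phi)\le m(\Om).
\end{equation}
For the reverse inequality, extend $\phi$ by zero to the air. It is enough to
find bounded functions in $H^1_{\rm loc}(M\setminus\Sigma_j)$ whose gradients
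converge to $\gr\phi$ in $L^2(M)$. The set of functions that can be approximated
in this way is a linear space, closed under $L^2$-convergence of gradients.

By the cut-off in ($i$) we may suppose that $\phi$ vanishes near $Z$. A
function that vanishes near $\Sigma$ needs no modification. So, by a partition
of unity, we may suppose that $\phi$ has compact support in a box and vanishes
outside one layer $\{u_i<t<u_{i+1}\}$.

Let $d=u_{i+1}-u_i\ge0$. Let $\zeta_\tau$ equal $0$ on $[0,\tau]$ and $1$ on
$[2\tau,\infty)$, and be affine in between. Choose
$0\le\beta\in C_c^\infty(U_{2s})$ equal to $1$ on the projection of the support
of $\phi$. Since $d\,\zeta_\tau'(d)\le2$,
\[
\int\phi^2|\gr\zeta_\tau(d)|^2\,d\xi\,dt
\le C\int\beta\,\zeta_\tau'(d)|\gr d|^2\,d\xi
=-C\int\zeta_\tau(d)\dv(\beta\gr d)\,d\xi .
\]
The function $\dv(\beta\gr d)$ belongs to $L^2$, has integral zero, and vanishes
almost everywhere on $\{d=0\}$. So the right side tends to zero with $\tau$.
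Thus we may replace $\phi$ by $\zeta_\tau(d)\phi$, which vanishes where
$d\le\tau$.

Over $\{d>\tau/2\}$, map the corresponding layer of $f_j$ onto this layer by a
map that is affine in $t$ and fixes $\xi$. These maps tend to the identity in
$C^1$, and composition with them gives the required approximations.

It follows that $m(\Om_j)\to m(\Om)$, and by \eqref{usc} that
$\gr\bar\phi=\gr\phi$. By Lemma \ref{potential} the $L^2$-norms of the gradients
converge, so the convergence is strong.
\end{proof}

\subsection{The regularized problem}

For $\e>0$ and $f\in\mA$, put
\[
\om=(|\II|^2+\e|\II|^4)\,\s,\qquad
J_\e=J+\frac{\e D}2\int|\II|^4\,d\s .
\]
By \eqref{GB},
\begin{equation}\label{Je}
J_\e=\frac D2\,\om(M)+|\T|S(\nu)+V_g+\frac{\mu^2}{2m}.
\end{equation}
Clearly $\inf_\mA J_\e\to J_*$ as $\e\to0$. We consider only those $\e$ for
which this infimum is less than $J_*+1$.

\begin{lemma}
$J_\e$ has a minimizer $f_\e$ in $\mA$.
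\end{lemma}

\begin{proof}
We use the compactness theorem of Langer \cite{L}, in the form proved by
Breuning \cite{Br}. It concerns sequences of $W^{2,p}$ immersions, $p>2$, of a
closed connected surface into a bounded subset of a Euclidean space, with
bounded area and bounded $\int|\II|^p$. After reparametrization, a subsequence
converges in $C^1$ to a $W^{2,p}$ immersion.

Embed the flat torus $\T$, and hence $M$, isometrically in a Euclidean space.
By \eqref{bounds} the theorem applies to a minimizing sequence, and the limit
belongs to $\mA$ by a diagonal argument. The sequence converges off the empty
set, and its sheets converge weakly in $W^{2,4}$. The curvature integrands are
convex in $\gr^2u_i$, with coefficients that depend continuously on $\gr u_i$.
Hence the first term in \eqref{Je} is lower semicontinuous. The other terms are
continuous, by Lemma \ref{mass}($ii$).
\end{proof}

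\subsection{Estimates independent of $\e$}

In this subsection $f=f_\e$, and no constant depends on $\e$.

\begin{lemma}\label{decay}
One can choose $\delta$ and $r_1$, and find $\vartheta<1$, such that
\[
\om(B_r(q))\le\vartheta\,\om(B_{Lr}(q))+C\sqrt r
\]
whenever $B_{Lr}(q)$ is flat.
\end{lemma}

\begin{proof}
We may suppose that $\Sigma$ meets $B_r(q)$. Take the box of Lemma \ref{box},
and let $Y=U_{2s}\setminus U_s$. Let $\ell_i$ be the affine function that has the
same mean value and the same mean gradient on $Y$ as $u_i$, and put
\[
\tau=\max_i\|u_i-\ell_i\|_{L^\infty(Y)},\qquad v_i=\ell_i+(2i-N-1)\tau .
\]
On $Y$ we have $v_{i+1}-v_i\ge u_{i+1}-u_i\ge0$. Since the $v_i$ are affine, they
are ordered on the whole disc. They have the same symmetry as the $u_i$.
Moreover $|v_i-u_i|\le24N_0\delta s$ on $U_{2s}$. So, if $\delta$ is small,
$|v_i|<b$ and the functions \eqref{replace} have slope at most $1$.

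For $p=2$ and $p=4$, the Poincar\'e and Sobolev inequalities on $Y$ give
\[
s^{-1}\|\gr(u_i-\ell_i)\|_{L^p(Y)}+s^{2/p-2}\tau
\le C\sum_{i'}\|\gr^2u_{i'}\|_{L^p(Y)} .
\]
Since $\tilde u_i=v_i+(1-\chi)(u_i-v_i)$, it follows that
\[
\sum_i\int_{U_{2s}}|\gr^2\tilde u_i|^p\le C\sum_i\int_Y|\gr^2u_i|^p .
\]
On graphs of bounded slope, $|\II|$ is comparable with $|\gr^2u|$. Hence, with
$Q'=Q\cap\{|\xi|<s\}$, the new surface satisfies
$\tilde\om(Q)\le C_1\,\om(Q\setminus Q')$ for some $C_1>1$.

The replacement changes $A$ by $O(s^2)$ and $V_g$ by $O(s^3)$. It changes $m$
by $O(\sqrt s)$, by Lemma \ref{mass}($i$), and we take $r_1$ so small that
this is less than $m/2$. The minimality of $f$ and \eqref{Je} give
\[
\om(Q)\le C_1\big(\om(Q)-\om(Q')\big)+C\sqrt s .
\]
The lemma follows with $\vartheta=1-1/C_1$. This last step is Widman's
hole-filling device \cite{Wi}.
\end{proof}

By iteration there is $\alpha>0$ such that, if $B_r(q)$ is flat,
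\[
\om(B_s(q'))\le C\,\Theta\,(s/r)^{2\alpha},\qquad
\Theta=\om(B_r(q))+\sqrt r,
\]
for all $q'\in B_{r/2}(q)$ and $s\le r/2$. Morrey's Dirichlet growth theorem
\cite[Ch.~III]{G}, applied to $\gr u$, now gives
\begin{equation}\label{holder}
|\gr u(\xi)-\gr u(\xi')|\le C\sqrt\Theta\,\Big(\frac{|\xi-\xi'|}r\Big)^\alpha
\end{equation}
for every sheet $u$, at points whose images lie in $B_{r/4}(q)$. It remains to
find flat balls whose size does not depend on $\e$. We use the point-selection
argument of \cite{CS}.

\begin{lemma}\label{epsreg}
There is $\eta>0$ such that $B_{\eta R}(q)$ is flat whenever
$\om(B_R(q))+\sqrt R\le\eta$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of minimizers and balls for which
$\om(B_R(q))+\sqrt R\to0$ and $R/r_f(q)\to\infty$. Let $q'$ maximize
$(R-|q'-q|)/r_f(q')$ on $\overline B_R(q)$. Denote the maximum by $2\lambda$, and
put $r=r_f(q')$. Then $\lambda\to\infty$, $r\to0$, and $r_f\ge r/2$ on
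$B_{\lambda r}(q')$. Since $B_{2r}(q')$ is not flat, it contains two points of
$\Sigma$ whose tangent planes make an angle greater than $\delta$.

Dilate about $q'$ by the factor $1/r$. By \eqref{holder}, the oscillation of
the normal tends to zero, uniformly along curves of bounded length on the
immersed surface that start at either point. So each of the two points lies
on a graph over a disc in its tangent plane, where the radius tends to
infinity and the slope tends to zero. Along a subsequence these graphs converge,
locally in $C^1$, to two planes that are not parallel. They therefore eventually
intersect transversally, which is impossible in $\mA$.
\end{proof}

\subsection{The limit}

Let $\e_j\to0$ and $f_j=f_{\e_j}$, so that $J(f_j)\to J_*$. After passing to a
subsequence, $\Sigma_j$ converges to a compact connected set $\Sigma$, and
$\s_j\to\s$ and $\om_j\to\om_\infty$ as measures. By \eqref{bounds},
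$\s(B_r)\le Cr^2$. The set
\[
Z=\{q:\om_\infty(\{q\})\ge\eta\}\subset\Sigma
\]
is finite and symmetric.

If $q\in\Sigma\setminus Z$, then by Lemma \ref{epsreg} a fixed ball about $q$ is
flat for all large $j$. Apply Lemma \ref{box} in a concentric ball of a quarter
of the radius. Along a subsequence the centre and the dimensions of the box are
constant and its axis converges. For large $j$, the measure $\s_j$ is stacked
in the limiting box, which is adapted, and we may suppose that the number of
sheets is constant. By \eqref{holder}, a further subsequence of the sheets
converges in $C^1$, and weakly in $W^{2,2}$, to ordered $C^{1,\alpha}$ sheets.
A diagonal argument gives countably many such boxes, whose inner parts
$\{|\xi|<s\}$ cover $\Sigma\setminus Z$. Since $\Sigma$ has no isolated points,
it is the support of $\s$.

We may also suppose that a chosen point of each component of $M\setminus\Sigma$
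lies either in $\Om_j$ for all large $j$, or outside $\Om_j$ for all large $j$.
Let $\Om$ be the union of the components of the first kind. Then $(\s,\Om)$ is a
symmetric configuration, and $f_j$ converges to it off $Z$. By Lemma
\ref{mass}($ii$) and the lower semicontinuity of $W$, its energy is at most
$J_*$. This proves part ($a$) of Theorem \ref{thm:all}.

\section{Euler equation and regularity of the solution}\label{sec:Euler}

We now prove parts ($b$), ($c$) and ($d$) of Theorem \ref{thm:all}.

\subsection{The Euler equation}

\begin{lemma}\label{strong}
In the inner part of each of the boxes just constructed, the sheets converge
strongly in $W^{2,2}$, and the integral of $\e_j|\II_j|^4$ tends to zero.
\end{lemma}

\begin{proof}
Let $u_i^j$ and $u_i$ be the sheets of $\s_j$ and $\s$. Let $v_i^j$ be the
convolution of $u_i$ with a non-negative radial mollifier. We let its width tend
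to zero so slowly that $\e_j\|\gr^2v_i^j\|_{L^4}^4\to0$. Convolution preserves
order and symmetry, so \eqref{replace} defines $\tilde f_j\in\mA$. This sequence
also converges off $Z$ to $(\s,\Om)$. By \eqref{Je}, Lemma \ref{mass}($ii$) and
the minimality of $f_j$,
\[
\om_j(Q)\le\tilde\om_j(Q)+o(1).
\]
Since $u_i^j-v_i^j\to0$ in $C^1$,
\begin{align*}
\gr^2\tilde u_i^j&=\chi\gr^2u_i+(1-\chi)\gr^2u_i^j+o(1)&&\text{in }L^2,\\
\e_j^{1/4}\gr^2\tilde u_i^j&=(1-\chi)\,\e_j^{1/4}\gr^2u_i^j+o(1)&&\text{in }L^4 .
\end{align*}
The first derivatives converge uniformly, so by convexity
\[
\tilde\om_j(Q)\le\int_Q\chi|\II|^2\,d\s+\int_Q(1-\chi)\,d\om_j+o(1).
\]
Therefore $\limsup\int_Q\chi\,d\om_j\le\int_Q\chi|\II|^2\,d\s$. Since $|\II|^2$
is a positive definite quadratic form in $\gr^2u$, and the sheets converge
weakly in $W^{2,2}$, both assertions follow.
\end{proof}

Let $X\in C_c^\infty(M;\R^3)$ be equivariant under $G$, with flow $\Psi_t$. Then
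$\Psi_t\circ f_j\in\mA$, and
\[
m(\Psi_t\Om_j)\ge\mM_{\Psi_t\Om_j}(\Phi_j\circ\Psi_t^{-1}-x),
\]
with equality at $t=0$. Use the right side in place of $m$ in
$J_{\e_j}(\Psi_t\circ f_j)$. This gives a differentiable function of $t$ with a
minimum at $t=0$. Under the flow, the metric has the variation
$e_a\cdot\gr_{e_b}X+e_b\cdot\gr_{e_a}X$. The normal component of the variation
of $\II(e_a,e_b)$ is that of $\gr^2X(e_a,e_b)+\gr_{\II(e_a,e_b)}X$.
Differentiation therefore shows that $f_j$ satisfies \eqref{weak}, with
$c_j=\mu/m(\Om_j)$ and $T_j=S'(\nu_j)$, up to an error of at most
\[
C\e_j\int\big(|\II_j|^4|\gr X|+|\II_j|^3|\gr^2X|\big)\,d\s_j .
\]
If $X$ is constant near each point of $Z$, Lemmas \ref{strong} and
\ref{mass}($ii$) allow us to pass to the limit, and we obtain \eqref{weak}.

For any other equivariant $X$, subtract $(X-X(q))\beta_r$ near each $q\in Z$,
where $\beta_r$ is a radial cut-off that equals $1$ near $q$ and is supported in
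$B_r(q)$. The subtracted field has first derivatives $O(1)$ and second
derivatives $O(1/r)$. Since $\s(B_r)\le Cr^2$, its contribution to \eqref{weak}
is at most a constant multiple of
\[
\int_{B_r}(1+|\II|^2)\,d\s+\Big(\int_{B_r}|\II|^2\,d\s\Big)^{1/2}
+\int_{\Om\cap B_r}(1+|\gr\Phi|^2),
\]
which tends to zero with $r$. So \eqref{weak} holds for all equivariant $X$.

Finally, $\s$, $\Om$ and $\gr\Phi\otimes\gr\Phi$ are symmetric. Hence the left
side of \eqref{weak} is unchanged when an arbitrary $X$ is averaged over $G$.
This proves part ($b$).

\subsection{The exceptional points}

Let $q\in Z$. Choose $r_j\to0$ so slowly that, for balls centred at $q$ and every
$\lambda>0$,
\begin{gather*}
\frac{\s_j(B_{\lambda r_j})}{\pi\lambda^2r_j^2}\to\theta(q),\qquad
\om_j(B_{\lambda r_j}\setminus B_{r_j/\lambda})\to0,\\
\liminf\om_j(B_{r_j})\ge\eta,\qquad\e_j/r_j^2\to0 .
\end{gather*}
Dilate about $q$ by the factor $1/r_j$. By Lemma \ref{epsreg} and
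\eqref{holder}, a subsequence converges in $\R^3\setminus\{0\}$, locally and
sheet by sheet in $C^1$, to a limit with planar sheets. The limit is a sum of
planes, and they are parallel because they do not cross. Its area in $B_\lambda$
is proportional to $\lambda^2$, so they all pass through the origin. Thus the
limit is one plane $\{t=0\}$ with integer multiplicity $\theta(q)$. This
multiplicity is not zero, because the connected surface $\Sigma_j$ meets
$B_{r_j}$ and is not contained in $B_{2r_j}$. The plane is invariant under the
stabilizer of $q$.

Suppose that $\theta(q)=1$. In the dilated coordinates, let
$Q=\{|\xi|<2,\ |t|<2\}$. For large $j$, the surface does not meet the top or the
bottom of $Q$. Its part in $\overline Q\cap\{|\xi|\ge1/2\}$ is the graph of one
function $u^j$, and $u^j\to0$ in $C^1$. Hence $f_j^{-1}(\overline Q)$ is a
subsurface of the torus with a single boundary curve. It is a disc, because its
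image lies in a ball and $f_j$ is injective on the fundamental group.

Replace this disc by the graph of $(1-\chi)u^j$ over $U_2$, where $\chi$ is the
cut-off in \eqref{replace} with $s=1$, and do the same at each image of $q$ under
$G$. The operation applies equally to the embeddings that approximate $f_j$, so
it produces an element of $\mA$. In the original coordinates,
\[
\tilde\om_j(Q)\le C\om_j(B_{3r_j}\setminus B_{r_j})
+C(1+\e_jr_j^{-2})\,o(1)\to0,
\]
whereas $\liminf\om_j(Q)\ge\eta$. The last three terms in \eqref{Je} change by
$O(\sqrt{r_j})$. This contradicts the minimality of $f_j$, and proves part ($c$).

\subsection{Regularity and the dynamic boundary condition}

On $\Sigma\setminus Z$ the multiplicity is an upper semicontinuous function with
values in the positive integers. In any relatively open set it is therefore
locally constant near the points at which it is least. So the points described in
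part ($d$) are dense and, by part ($c$), they include all points at which
$\theta=1$.

Near such a point all the sheets coincide, so $\Sigma$ is the graph of one
function $u\in C^{1,\alpha}\cap W^{2,2}$, counted $N$ times. On each side that
contains fluid, \eqref{kinematic} is the homogeneous Neumann problem for the
Laplacian in a $C^{1,\alpha}$ domain. Hence $\Phi\in C^{1,\alpha}$ up to the
boundary. Define the pressure by
\[
\Pi=\tfrac12c^2(1-|\gr\Phi|^2)-gz\quad\text{in the fluid},\qquad
\Pi=0\quad\text{in the air}.
\]
Let $\Pi_-$ and $\Pi_+$ be its traces from $t<u$ and $t>u$.

In \eqref{weak} take $X=\zeta(\xi)\partial_t$ near the graph. By the divergence
theorem, the integral over $\Om$ equals $-\int(\Pi_--\Pi_+)\zeta\,d\xi$. The
integral over $\Sigma$ is $N$ times the first variation of
\[
\int\Big\{\frac D2\big(a(\gr u):\gr^2u\big)^2+Tw\Big\}\,d\xi,
\]
where $w=(1+|\gr u|^2)^{1/2}$ and
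$a(\gr u)=w^{-1/2}(\mathrm{Id}-w^{-2}\gr u\otimes\gr u)$. Therefore
\begin{equation}\label{graph}
\int\big(a(\gr u):\gr^2u\big)\big(a(\gr u):\gr^2\zeta\big)\,d\xi
=\int\big(F\cdot\gr\zeta+F_0\,\zeta\big)\,d\xi .
\end{equation}
Here $F_0=(\Pi_--\Pi_+)/(ND)\in C^\alpha$, and $F$ is a smooth function of
$(\gr u,\gr^2u)$ with $|F|\le C(1+|\gr^2u|^2)$. By mollification, \eqref{graph}
holds for compactly supported $\zeta\in W^{2,2}\cap W^{1,\infty}$.

Let $U_r$ now denote a small disc with arbitrary centre, and let $a_0$ be the
value of $a(\gr u)$ at the centre. Let $v$ solve $(a_0:\gr^2)^2v=0$ in $U_r$,
with $\zeta=u-v\in W^{2,2}_0(U_r)$. The Miranda--Agmon maximum principle
\cite{Ag} states that, on the unit disc, the $C^1$-norm of such a solution is
bounded by a constant times the $C^1$-norm of the function that provides its
Dirichlet data. Subtracting the tangent plane of $u$ at the centre and
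rescaling, we obtain $\|\gr\zeta\|_\infty\le Cr^\alpha$. Since also
$|a(\gr u)-a_0|\le Cr^\alpha$, testing both equations with $\zeta$ gives
\begin{equation}\label{compare}
\int_{U_r}|\gr^2(u-v)|^2\le Cr^\alpha E(r),\qquad
E(r)=\int_{U_r}(1+|\gr^2u|^2).
\end{equation}
Let $E_0(r)$ be the integral over $U_r$ of the squared deviation of $\gr^2u$ from
its mean on $U_r$. The interior estimates for $v$ and \eqref{compare} imply, for
$s<r$,
\[
E(s)\le C\big((s/r)^2+r^\alpha\big)E(r),\qquad
E_0(s)\le C(s/r)^4E_0(r)+Cr^\alpha E(r).
\]
By the standard iteration lemma \cite[Ch.~III, Lemma 2.1]{G}, first
$E(r)\le Cr^{2-\alpha/2}$ and then $E_0(r)\le Cr^{2+\alpha/2}$. Campanato's
criterion gives $u\in C^{2,\beta}$ with $\beta=\alpha/4$.

Suppose that $u\in C^{i,\beta}$ with $i\ge2$. Then $\Phi\in C^{i,\beta}$, the
coefficients $a(\gr u)$ and $F_0$ are in $C^{i-1,\beta}$, and
$F\in C^{i-2,\beta}$. The Schauder estimates for equations in divergence form
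\cite{ADN}, applied to difference quotients of \eqref{graph}, give
$u\in C^{i+1,\beta}$. So $u$ and $\Phi$ are smooth.

Under a normal displacement $\zeta n$, the area element has the relative
variation $2H\zeta$, and $H$ has the variation
$-\frac12(\Delta_\Sigma+4H^2-2K)\zeta$. Thus \eqref{weak} becomes
\begin{equation}\label{jump}
\Pi_--\Pi_+=NP,
\end{equation}
where $P$ is given by \eqref{pressure} with $n$ pointing towards $t>u$. If $N=1$,
exactly one side contains fluid, and \eqref{jump} is \eqref{dynamic}. This
proves part ($d$).

\section{Contact and three-dimensionality}\label{sec:contact}

\subsection{The contact inequality}

For each $f_j$, the part of the surface outside a vertical cylinder of radius
$\rho$ has area at least $|\T|-\pi\rho^2$. Hence the limit satisfies
\[
\s(B_\rho(q))\le\pi\rho^2+A-|\T|\qquad\forall q\in M .
\]
If $\theta(q)\ge2$, then \eqref{mono} with $R=\rho$ gives \eqref{LiYau}.

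If there is no contact point, then $Z=\emptyset$ and $\Sigma$ is a smooth closed
embedded surface, by parts ($c$) and ($d$). For large $j$ the surface $\Sigma_j$
is a single-sheeted normal graph over $\Sigma$. So the limit belongs to $\mS$,
and it minimizes $J$ because $J\le J_*$. A bounded periodic harmonic function in
a lower half-space has a gradient that decays with depth. Hence all of
\eqref{classical} holds. This proves part ($e$), and completes the proof of
Theorems \ref{thm:all} and \ref{thm:physical}. \qed

\medskip

In the examples we use the following remark. Suppose that a symmetric surface
with $m>0$ is invariant under the translations in a horizontal direction. That
direction is not the $x$-direction, since then $\int_\Om\phi_x=0$ and $m=0$. If
it were oblique, symmetry would give a second direction of invariance, and hence
invariance in $x$. So a wave that is not three-dimensional is independent of
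$y$. Because $(\pi/k,\pi/l)\in\Lambda$, it then has period $\pi/k$ in $x$, which
is half the period of the basic pattern.

\subsection{Smooth hexagonal waves}

When $T=0$ the area must be controlled by the bending energy. The next lemma
combines an intrinsic isoperimetric inequality with a test-function argument of
the type used by Reilly \cite{R}.

\begin{lemma}\label{area}
If $f\in\mA$ and $W<2\pi$, then
\[
1-\nu^{-2}\le\frac{2W}{\varkappa},\qquad
\varkappa=\min\Big\{4\pi-2W,\ \frac{64\rho^2}A\Big\}.
\]
\end{lemma}

\begin{proof}
By approximation it suffices to treat a smooth immersion that induces an
isomorphism of fundamental groups. We work on the torus with the induced metric.
We claim that a domain of area $v$, with smooth boundary of length $\ell$,
satisfies
\begin{equation}\label{iso}
\ell^2\ge\varkappa\,v(A-v)/A .
\end{equation}
If one boundary curve is not contractible, then at least two are not. In that
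case $\ell\ge4\rho$, and \eqref{iso} follows because $v(A-v)\le A^2/4$.

Otherwise each boundary curve bounds a disc, and these discs cover either the
domain or its complement. Huber's inequality \cite{Hu} states that a disc of area
$v'$ and perimeter $\ell'$ satisfies $\ell'^2\ge(4\pi-2\int K^+)v'$. Since
$K\le H^2$, it follows that $\ell^2\ge(4\pi-2W)\min\{v,A-v\}$, which implies
\eqref{iso}.

On the round sphere of area $A$, spherical caps give equality in \eqref{iso} with
$\varkappa=4\pi$, and the first nonzero eigenvalue of the Laplacian is $8\pi/A$.
Symmetric rearrangement onto that sphere, as in \cite{BBG}, therefore gives
\[
\int|\gr\psi|^2\,d\s\ge\frac{2\varkappa}A\int|\psi-\bar\psi|^2\,d\s
\]
for all smooth $\psi$ on the torus, where $\bar\psi$ is the mean. Apply this to
the components of $n$. The surface is homologous to a horizontal torus, so
$|\bar n|=1/\nu$. By \eqref{GB}, $\int|\gr n|^2\,d\s=4W$. Hence
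$4W\ge2\varkappa(1-\nu^{-2})$.
\end{proof}

Next we estimate the energy of a trial surface, the graph of
$\eta_0=a\cos kx\cos ly$. We use the potential $e^{\kappa(z-\eta_0)}\varphi$,
where $\varphi=\sin kx\cos ly$. For this potential,
\begin{gather*}
\int_\Om\phi_x=-\int_\T\varphi\,\partial_x\eta_0=\frac{ak}4\,|\T|,\\
\int_\Om|\gr\phi|^2
=\frac1{2\kappa}\int_\T\big(|\gr\varphi-\kappa\varphi\gr\eta_0|^2
+\kappa^2\varphi^2\big)
=\frac\kappa4\Big(1+\frac{9k^2+l^2}{32}\,a^2\Big)|\T| .
\end{gather*}
Maximizing over its multiples, we obtain
\begin{equation}\label{trial m}
\frac{m}{|\T|}\ge\frac{k^2a^2}{4\kappa\big(1+(9k^2+l^2)a^2/32\big)} .
\end{equation}
For a graph, $\int|\II|^2\,d\s\le\int_\T|\gr^2\eta_0|^2$ and
$A-|\T|\le\frac12\int_\T|\gr\eta_0|^2$. So, when $S=T(\nu-1)$,
\[
\mE+V_g\le\tfrac18(g+T\kappa^2+D\kappa^4)\,a^2|\T| .
\]
The choice $a^2=4\kappa I/(k^2c_0)$ gives
\begin{equation}\label{trial J}
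\frac J{|\T|}\le c_0I+\frac{\kappa(9k^2+l^2)}{16k^2}\,I^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:hex}]
Choose units in which $k=D=1$. Then
\[
\rho=\pi,\qquad|\T|=2\sqrt3\,\pi^2<34.2,\qquad\kappa^2=\tfrac43,\qquad
\kappa^5\le c_0^2<6.1 .
\]
Apply Theorem \ref{thm:all} with $S(\nu)=T(\nu-1)+(\nu-2)_+^2$, which satisfies
(H1,2). Since $c_0I\le1/8$, the trial surface has $a^2\le9/32$ and $\nu<2$. So
\eqref{trial J} applies, and gives
\begin{equation}\label{hexJ}
J_*\le\Big(1+\frac7{96\kappa^4}\Big)c_0\mu<1.042\,c_0\mu<4.5 .
\end{equation}
Hence $W<9/4$ and $\nu<3$ for $f_j$ when $j$ is large. By Lemma \ref{area}, either
\[
1-\nu^{-2}\le\frac{4.5}{4\pi-4.5}<0.558
\qquad\text{or}\qquad
\nu^{-1}-\nu^{-3}\le\frac{4.5\,|\T|}{64\pi^2}<0.244 .
\]
The first inequality implies $\nu<1.51$. The second fails on $[1.5,3]$, where
$\nu^{-1}-\nu^{-3}\ge8/27$. Thus the limit has $\nu\le1.51$ and $W\le9/4$. Its
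tension is therefore $T$, and the left side of \eqref{LiYau} is at most
\[
\frac9{16\pi}+0.51\,\frac{2\sqrt3}\pi<0.75 .
\]
So the wave is classical.

Suppose that it is not three-dimensional. Then its cross-section is a smooth
embedded curve of period $\pi$ and length $\pi\nu$ per period. The unit tangent
has mean $(1/\nu,0)$ with respect to arclength, so Wirtinger's inequality gives
\begin{equation}\label{wirt}
W\ge|\T|\,(\nu^2-1)/\nu^3 .
\end{equation}
Since $W\le9/4$ and $\nu\le1.51$, this forces $\nu<1.04$.

To bound $m$ we follow Carleman's proof of the isoperimetric inequality
\cite{C}. Let $\mathcal Z$ map the half-plane $\{\operatorname{Im}w<0\}$
conformally onto the cross-section of the fluid, with
$\mathcal Z(w+\pi)=\mathcal Z(w)+\pi$. Write
\[
\mathcal Z'=\sum_{n\ge0}b_ne^{-2inw}=\Big(\sum_{n\ge0}d_ne^{-2inw}\Big)^2,
\qquad b_0=d_0=1 .
\]
Then $\nu=\sum|d_n|^2$ and, up to a constant,
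$\phi=\operatorname{Re}(w-\mathcal Z)$. By the Cauchy--Schwarz inequality,
\[
\frac m{|\T|}=\sum_{n\ge1}\frac{|b_n|^2}{4n}
\le\sum_{n\ge1}\frac{n+1}{4n}\sum_{i=0}^n|d_i|^2|d_{n-i}|^2
\le\frac{\nu^2-1}2 .
\]
Together with \eqref{wirt}, this gives
\[
\frac J{|\T|}\ge\frac{2(\nu^2-1)}{\nu^3}+\frac{I^2}{\nu^2-1}
\ge2\sqrt2\,\nu^{-3/2}I>2.66\,I .
\]
But $J/|\T|<1.042\sqrt{6.1}\,I<2.58\,I$ by \eqref{hexJ}. This contradiction
completes the proof.
\end{proof}

\subsection{Arbitrarily high three-dimensional waves}

\begin{proof}[Proof of Theorem \ref{thm:tall}]
Choose units in which $k=1$, and take $\{|x|<\pi,\ |y|<\pi/(2l)\}$ as a period
cell.

Suppose first that the wave is not three-dimensional, so that $\Sigma$ and $\Om$
are independent of $y$ and have period $\pi$ in $x$. Since $\Sigma$ is connected,
it meets every line in the $x$-direction whose level lies between $\min_\Sigma z$
and $\max_\Sigma z$. By the area formula, almost every such line avoids $Z$ and
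meets the sheets transversally. Fluid and air alternate, so the number of
intersections in a period $\pi$, counted with multiplicity, is even, and hence at
least $2$. Therefore $\nu\ge2h/\pi$. With \eqref{mh} this gives
\begin{equation}\label{2D}
\frac J{|\T|}\ge T\Big(\frac{2h}\pi-1\Big)+\frac{I^2}{2h}
\ge2I\sqrt{T/\pi}-T .
\end{equation}

We now construct a surface with less energy. For large $d$, let $\Gamma$ be a
smooth embedded curve in the $(x,z)$-plane, symmetric about $x=0$ and
$2\pi$-periodic, which coincides with $z=0$ for $1\le|x|\le\pi$. Between $x=-1$
and $x=1$ it descends to depth $d$ along one side of a slit of width $d^{-2}$
about $x=0$, turns in a loop of size $d^{-1/3}$, and returns along the other side.
It can be drawn with length $2d+O(1)$ per period, and with bending and
gravitational energies $O(d^{1/3})$.

Let $y_0=\pi/(2l)-2$. Take the surface whose cross-section is $\Gamma$ for
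$|y|\le y_0$ and the line $z=0$ for $y_0+1\le|y|\le\pi/(2l)$. In between, let the
cross-section follow a fixed smooth isotopy of symmetric periodic embedded curves,
stationary near its ends. Extended $\Lambda$-periodically, this surface belongs to
$\mS$. The energy of the transition regions does not depend on $l$.

Let $\beta(y,z)$ be the smaller of $1$ and the distance to the complement of the
rectangle $\{|y|<y_0,\ -d<z<-1\}$. The function $\phi=(\pi-x)\beta(y,z)$,
$0<x<2\pi$, extends periodically to an admissible potential, because its
discontinuity lies in the slit. Hence
\[
m\ge\int_\Om\big(2\beta-\beta^2-(\pi-x)^2|\gr\beta|^2\big)\ge|\T|(d-C)-Cd,
\]
where $C$ is independent of $d$ and $l$. Since $|\T|\to\infty$ as $l\to0$,
\[
\limsup_{l\to0}\frac{J_*}{|\T|}\le\frac{Td}\pi+\frac{I^2}{2(d-C)}+Cd^{1/3}.
\]
With $d=I\sqrt{\pi/(2T)}$, the right side is $I\sqrt{2T/\pi}+O(I^{1/3})$. For
large $I$ this is less than the right side of \eqref{2D}. So the wave is
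three-dimensional when $l$ is small. Moreover $J_*\le2I|\T|\sqrt{T/\pi}$, and
\eqref{height} gives $h\ge\frac14I\sqrt{\pi/T}$.
\end{proof}

\end{document}
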